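\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\Sg}{\mathfrak S}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{The Euler--Kronecker constant of almost every cyclotomic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\gamma_m$ be the Euler--Kronecker constant of the $m$th cyclotomic field. Ford, Luca and Moree deduced from the Elliott--Halberstam conjecture that $\gamma_q\sim\log q$ for almost all primes $q$. We prove unconditionally that $\gamma_q=\log q+O((\log q)^\eps)$ for almost all primes $q$. Ihara's conjectured inequalities fail for $O(Q/\log^3Q)$ primes $q\le Q$, and this order is attained if the Hardy--Littlewood conjecture holds for one specific triple. For conductors with boundedly many prime factors, we show unconditionally that the inequalities fail infinitely often.
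\end{abstract}

\section{Introduction}

Let $\gamma_m$ be the constant term at $s=1$ of the logarithmic derivative of the Dedekind zeta function of $\mathbb Q(e^{2\pi i/m})$. For an odd prime $q$, the number of $n\le x$ with $q\nmid\phi(n)$ has an expansion $x(\log x)^{-1/(q-1)}(e_0(q)+e_1(q)/\log x+\cdots)$. Ford, Luca and Moree \cite[Proposition 2, Theorem 3]{FLM} showed that
\begin{equation}\label{e1}
(q-1)\frac{e_1(q)}{e_0(q)}=1-\gamma+\frac{\gamma_q+O(1)}{q-1}.
\end{equation}
Ihara \cite{Ih} had conjectured that, for all large primes $q$,
\begin{equation}\label{ihara}
(\tfrac12-\eps)\log q<\gamma_q<(\tfrac32+\eps)\log q.
\end{equation}
By \cite[Theorems 5 and 6]{FLM}, the Hardy--Littlewood conjecture (HL) contradicts \eqref{ihara}, and the Elliott--Halberstam conjecture (EH) gives $\gamma_q\sim\log q$ for almost all primes. The two together make $\gamma_q/\log q$ dense in $(-\infty,1]$. Also on EH, Hong, Ono and Zhang \cite{HOZ} showed that $|\gamma_m-\log m|$ has mean $o(\log Q)$ over $Q<m\le2Q$. Unconditionally, Murty \cite{Mu} proved that $|\gamma_q|$ has mean $O(\log Q)$ over primes, and Fouvry \cite{Fo} that $\gamma_m$ has mean $\log Q+O(\log\log Q)$ over integers.

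We remove EH from these results, and at the same time reduce the error $o(\log q)$ to $O((\log q)^\eps)$. Put
\[
s_m=\frac{\phi(m)}m\sum_{\substack{a\le\log m\\ am+1\text{ prime}}}\frac1a .
\]

\begin{Thm}\label{main}
Fix $\eps,A>0$. There is a set $\mc X$ with $\sum_{m\le Q,\,m\in\mc X}(1+|\gamma_m|)\ll Q(\log Q)^{-A}$ such that, for all integers $m\ge3$ outside $\mc X$,
\[
\gamma_m=(1-s_m)\log m+O\big((\log m)^\eps\big).
\]
\end{Thm}

\begin{Thm}\label{mean}
For every $\eps>0$,
\[
\frac1{\pi(Q)}\sum_{q\le Q}|\gamma_q-\log q|\ll(\log Q)^\eps,\qquad
\frac1Q\sum_{m\le Q}|\gamma_m-\log m|\ll(\log Q)^\eps .
\]
In particular, almost all primes $q$ satisfy
\[
\gamma_q=\log q+O((\log q)^\eps),\qquad
\frac{e_1(q)}{e_0(q)}=\frac{1-\gamma}{q-1}+\frac{\log q+O((\log q)^\eps)}{q^2}.
\]
\end{Thm}

Heuristically $\gamma_q-\log q$ is usually close to $\log\log q$, so no further power of $\log q$ should be available.

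\subsection{Ihara's conjecture}

As in \cite{FLM}, a set $\mc A=\{a_1,\dots,a_k\}$ of positive integers is \emph{admissible} if $n\prod(a_in+1)$ has no fixed prime factor. Conjecture HL for $\mc A$ says that all the $a_iq+1$ are prime for $\gg Q/(\log Q)^{k+1}$ primes $q\le Q$. Let $M_k$ be the supremum of $\sum_{a\in\mc A}1/a$ over admissible sets with at most $k$ elements.

\begin{Thm}\label{dev}
{\rm(i)} If $c<1-M_{k-1}$, then $\gamma_q\le c\log q$ for $O(Q/(\log Q)^{k+1})$ primes $q\le Q$. Moreover, \eqref{ihara} fails for $O_\eps(Q/\log^3Q)$ primes $q\le Q$, and $\gamma_q\le0$ for $O(Q/\log^8Q)$ of them.

{\rm(ii)} If HL holds for an admissible set $\mc A$ of size $k$, then $\gamma_q/\log q=1-\sum_{a\in\mc A}1/a+o(1)$ for $\gg Q/(\log Q)^{k+1}$ primes $q\le Q$.
\end{Thm}

Thus HL for $\{2,6\}$ already refutes \eqref{ihara}, and makes the exponent $3$ sharp when $\eps<1/6$. HL for $\{2,6,8,12,18,20,26\}$ makes the exponent $8$ sharp; the conditional lower bound in \cite[Proposition 4]{FLM} has exponent $2090$. The reciprocal sums of admissible sets are dense in $[0,\infty)$ \cite[\S3.3]{FLM}, so HL alone makes $\gamma_q/\log q$ dense in $(-\infty,1]$.

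We do not disprove \eqref{ihara} for primes unconditionally. We can do so for almost primes.

\begin{Thm}\label{almost}
There is an absolute constant $C$ such that, for every $y$, we have $\liminf\gamma_m/\log m<\frac12$ as $m$ runs through the products of at most $C$ primes, all greater than $y$.
\end{Thm}

\subsection{Primes in progressions to very large moduli}

Throughout, $Q$ is large and $L=\log Q$. The letters $p,q,\ell$ denote primes, and $n\sim N$ means $N<n\le2N$. We write $L^{-\infty}$ for a \emph{negligible} quantity, one that is $O(L^{-B})$ for every fixed $B$. Implied constants may depend on all fixed parameters and are ineffective. Let
\[
\Sg(h)=\prod_{\ell\mid h}\frac{\ell}{\ell-1}\prod_{\ell\nmid h}\Big(1-\frac1{(\ell-1)^2}\Big).
\]

\begin{prop}\label{key}
Fix $0<\eta<1/10$, $A>0$ and an integer $K\ge K_0(\eta,A)$. Suppose that
\begin{equation}\label{range}
\log G\ge L^{2\eta},\qquad \log P\ge L^{2\eta}\log G,\qquad (\log P)^2\le L^{1-2\eta}\log G .
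\end{equation}
Let $\mc G$ be the set of primes in $(G,G^{L^\eta}]$, and $\mc K$ the set of products $k\sim H$ of $K$ distinct primes of $\mc G$. Let $\mc I\subset(P,2P]$ be an interval. Then, for $Q\le Y\le2Q^3$,
\[
\sum_{h\sim Y}\Big|\sum_{k\in\mc K}\sum_{p\in\mc I}\frac{\Lambda(kph+1)-\Sg(kph)}{kp}\Big|^2\ll YL^{-A}.
\]
\end{prop}

Our starting point is the determinant method of the preprint \cite{OAI}, which has antecedents in Helfgott and Radziwi\l\l\ \cite{HeR}. From \cite{OAI} we take the determinant equation, the use of sifted coefficients, the padding by auxiliary primes, and the comparison with a major arc kernel. See also \cite{LWW,Two}. The major arcs are treated by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}.

In \cite{OAI} the selected primes are below $\exp(L^{1/5})$. Later work reaches $\exp(L^{1/2-\eps})$ (see \cite[\S1.2.2]{Wa}), and Lichtman \cite{Li} saves $L^{1/2-\eps}$ for the M\"obius function on shifted primes. That range would leave an error $(\log m)^{1/2+\eps}$ in Theorem \ref{main}.

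We reach $\exp(L^{1-\eps})$ by replacing the long trace computation with two arguments. First we show combinatorially that small sets in the padded graph expand. As in \cite{ABS}, this confines the large eigenvalues to a thin subspace. This subspace is invariant under a shear, which supplies enough independent randomness for a random submatrix estimate in the style of \cite{RV}. No theorem from the recent preprints is assumed.

Section \ref{S2} deduces the theorems from Proposition \ref{key}. Section \ref{S3} reduces that proposition to a minor arc bound, which is proved in Sections \ref{S4} and \ref{S5}.

\section{Estimates for the Euler--Kronecker constants}\label{S2}

For distinct $a_1,\dots,a_t\le Q^3$, the upper bound sieve \cite[Theorem 2.2]{HaR} gives
\begin{equation}\label{sieve}
\#\{m\sim Q:\ a_1m+1,\dots,a_tm+1\text{ prime}\}\ll_t Q(L^{-1}\log L)^t .
\end{equation}
If $m$ is also required to be prime, the exponent becomes $t+1$. For bounded $a_i$ the factors $\log L$ may be dropped.

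\begin{lem}\label{moment}
Let $1\le T\le L$, let $\mc B$ be a set of integers in $(T,Q^3]$, and put $\sigma=L/T+\sum_{a\in\mc B}1/a$. Let $Z(m)$ be the sum of $L/a$ over $a\in\mc B$ with $am+1$ prime. For fixed $\eps>0$, the sum of $Z(m)$ over those $m\sim Q$ with $Z(m)>L^\eps\sigma$ is $QL^{-\infty}$.
\end{lem}

\begin{proof}
Expand $Z(m)^t$, bound each repeated factor $L/a$ by $L/T$, and apply \eqref{sieve}. This gives $\sum_mZ(m)^t\ll_tQ(\sigma\log L)^t$ for every $t$. Since $\sigma\ll L$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat $m\sim Q$. Write $u_m\approx v_m$ if $\sum_{m\sim Q}|u_m-v_m|\ll QL^{-A-2}$. The limit formula recalled in \cite[\S1.3]{FLM} and the splitting law give
\[
\gamma_m=\lim_{x\to\infty}\Big(\log x-\phi(m)\sum_{\substack{n\le x\\ n\equiv1\,(m)}}\frac{\Lambda(n)}n\Big)-\sum_{\ell^\nu\|m}\frac{\phi(m/\ell^\nu)\log\ell}{\ell^f-1},
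\]
where $f$ is the order of $\ell$ modulo $m/\ell^\nu$. If $\ell^f-1=jm/\ell^\nu$, the last summand is at most $(\log\ell)/j$. The quadruple $(\ell,\nu,f,j)$ determines $m$. When $j\le Q^{1/10}$ we have $\ell\ll Q^{11/20}$, so there are $O(Q^{2/3})$ such quadruples. Hence the last sum is $\approx0$. The Bombieri--Vinogradov theorem and partial summation now give
\begin{equation}\label{trunc}
\gamma_m\approx\log(Q^2m)-\frac{\phi(m)}m\sum_{a\le Q^2}\frac{\Lambda(am+1)}a+O(1).
\end{equation}
For even $m$ we have $\Sg(am)=\Sg(m)\sum_{d\mid a,\,(d,m)=1}\mu^2(d)\prod_{\ell\mid d}(\ell-2)^{-1}$. For odd $m$ only even $a$ contribute, and we use this identity for $2m$. In both cases
\begin{equation}\label{singular}
\frac{\phi(m)}m\sum_{a\le Q^2}\frac{\Sg(am)}a=\log Q^2+O(1).
\end{equation}

Fix an integer $n>\max(5,5/\eps)$, and put $\eta=n^{-2}$ and $I=n^2-n-4$. For $2\le i\le I$ let $\mc G_i$ be the set of primes in $(\exp(L^{i\eta}),\exp(L^{(i+1)\eta})]$. Call $(i,i')$ \emph{allowed} if $2\le i'-i\le n$. In that case \eqref{range} holds for $G=\exp(L^{i\eta})$ and all $P$ in the range of $\mc G_{i'}$. Take $K$ from Proposition \ref{key} with exponent $2A+14$.

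Let $\omega(a)$ be the vector whose $i$th entry is the number of primes of $\mc G_i$ dividing $a$, and put $r(\mathbf v)=\sum_{(i,i')\text{ allowed}}\binom{v_i}Kv_{i'}$. In the manner of Ramar\'e's identity, define
\[
w(a)=\sum_{(i,i')\text{ allowed}}\ \sum_{\substack{a=kpj\\ j\le Q^2/(HP)}}\frac1{r(\omega(j)+K\mathbf e_i+\mathbf e_{i'})}.
\]
Here $k$ is a product of $K$ distinct primes of $\mc G_i$, and $p\in\mc G_{i'}$. Their ranges are split dyadically, with $k\sim H$ and $p\sim P$. Each weight depends only on $j,i,i'$. Putting $h=jm$ and using Cauchy's inequality with $\sum_{h\le2Q^3}\tau(h)^2/h\ll L^4$, we get from Proposition \ref{key}
\begin{equation}\label{good}
\sum_aw(a)\frac{\Lambda(am+1)-\Sg(am)}a\approx0 .
\end{equation}

We have $0\le w\le1$, and $w$ is supported in $(2L,4Q^2]$. Also $w(a)=1$ if $a\le Q^2$, $r(\omega(a))>0$, and no prime of $\bigcup\mc G_i$ divides $a$ twice. If $r(\omega(a))=0$, then at most two of any $n+1$ consecutive entries of $\omega(a)$ reach $K$, so at most $2n$ entries do. Since $\sum_{\ell\in\mc G_i}1/\ell=\eta\log L+o(1)$, an Euler product shows that $\mc B=\{a:w(a)\ne1_{a\le Q^2}\}$ satisfies
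\[
\sum_{a\in\mc B}\frac1a\ll1+L^{1-(I-1-2n)\eta}(\log L)^{O(1)}\ll L^{4/n}.
\]

It remains to sum $(1_{a\le Q^2}-w(a))(\Lambda(am+1)-\Sg(am))/a$ over $\mc B$. The terms with $\Sg$ give $O(L^{4/n}\log L)$. Proper prime powers give $\approx0$, by the divisor bound. Primes with $a>\log m$ give $\approx O(L^{5/n})$, by Lemma \ref{moment} with $T=L$. Primes with $a\le\log m$ give $(m/\phi(m))s_m\log m+O(\log^2L)$. With \eqref{trunc}--\eqref{good} this yields
\[
\gamma_m=(1-s_m)\log m+O(L^{5/n})+r_m,\qquad r_m\approx0 .
\]
Take $\mc X=\{m:|r_m|>1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
By \eqref{sieve}, the mean of $s_m\log m$ is $O(\log^3L)$, both over integers and over primes. Now use Theorem \ref{main} and \eqref{e1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dev}]
Let $\mc A_q=\{a\le\sqrt L:aq+1\text{ prime}\}$. By Theorem \ref{main} and Lemma \ref{moment} with $T=\sqrt L$, all but $O(QL^{-k-2})$ primes $q\le Q$ have $\gamma_q/\log q=1-\sum_{a\in\mc A_q}1/a+o(1)$. In particular they satisfy the upper bound in \eqref{ihara}.

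(i) By \eqref{sieve} we may discard the $q$ with $|\mc A_q|\ge2k+4$. If $\gamma_q\le c\log q$, the elements of $\mc A_q$ below a suitable constant then have reciprocal sum greater than $M_{k-1}$. They form an admissible set, as the value $n=q$ shows, so there are at least $k$ of them. The sieve bounds the number of such $q$ by $O(QL^{-k-1})$.

For the two special cases we need $M_1=\frac12$ and $M_6<1$. Admissible sets consist of even numbers, and six of these without $2$ have reciprocal sum below $0.8$. An admissible set containing $2$ has no element $\equiv1\pmod3$, and $\{2,6,8,12,14,18\}$ fails modulo $5$. Hence $M_6\le\frac12+\frac16+\frac18+\frac1{12}+\frac1{14}+\frac1{20}<1$.

(ii) By the sieve, $\mc A_q$ strictly contains $\mc A$ for $O(Q\sqrt L(L^{-1}\log L)^{k+2})$ primes $q\le Q$. So HL gives $\gg QL^{-k-1}$ primes with $\mc A_q=\mc A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
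Maynard \cite[Proposition 6.1 and the proof of Theorem 3.1]{Ma} gives absolute constants $k$ and $\rho>0$ with the following property. If $\{a_1,\dots,a_k\}$ is admissible and $\phi(a_i)\ge a_i/3$, then $\gg x/(\log x)^{k+1}$ integers $n\in[x,2x)$ have no prime factor below $x^\rho$ and make at least two of the $a_in+1$ prime.

Choose primes $r_{k-1},\dots,r_1>y$ in turn, with $r_i\equiv1\pmod{(k+1)!}$ and $r_i>10r_{i+1}\cdots r_{k-1}$. The numbers $a_i=2r_1\cdots r_{i-1}$ are admissible: modulo primes up to $k+1$, take $n\equiv-1$. Suppose $a_in+1$ and $a_jn+1$ are prime, with $i<j$. Put $m=a_in/2$ and $b=r_i\cdots r_{k-1}$. Then
\[
s_m\ge\Big(1-\frac1{5b}-o(1)\Big)\Big(\frac12+\frac1{2b}\Big)\ge\frac12+\frac1{4b}.
\]
These $m$ have boundedly many prime factors. By Theorem \ref{main} with $A=k+2$, infinitely many of them lie outside $\mc X$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{S3}

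Assume $\mc K\neq\emptyset$. Put $x=YHP$, $X=P/H$, $w_k=H/k$ and $w_p=1_{\mc I}(p)P/p$, and let $\mc P$ be the set of all primes $p\sim P$. Then $L=G^{o(1)}$, $H=P^{o(1)}$ and $\log P\le L^{1-4\eta}$. Shiu's theorem \cite{Sh} gives
\begin{equation}\label{shiu}
\sum_{n\ll x,\ n\equiv b\,(g)}\tau(n)^t\ll_t\tau((b,g))^t\,\frac xg\,L^{2^t-1}\qquad(g\le x^{1/2}).
\end{equation}

Call an integer \emph{rough} if it has no prime factor up to $z=\exp(L^{1-\eta})$, and let $\varrho$ be the indicator function of the rough integers. We may replace $\Lambda$ by $\Lambda\varrho$. With $U=x^{1/2+1/600}$ and $V=x^{1/600}$, Vaughan's identity gives, for $n>V$,
\begin{equation}\label{vaughan}
\Lambda\varrho(n)=\varrho(n)\sum_{d\mid n}(\lambda_d\log n+\lambda'_d)+(\alpha*\beta)(n),
\end{equation}
where
\begin{gather*}
\lambda_d=\mu\varrho(d)1_{d\le U},\qquad \lambda'_d=-\lambda_d\log d-\sum_{e\mid d,\ e\le V}\Lambda\varrho(e)\lambda_{d/e},\\
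\alpha_m=\varrho(m)\sum_{e\mid m,\ e>V}\Lambda(e),\qquad \beta_n=\mu\varrho(n)1_{n>U}.
\end{gather*}
The function $\mu\varrho$ is the convolution of $\mu$ with the indicator of the $z$-smooth numbers. By Rankin's method, those above $x^{1/4}$ have negligible reciprocal sum. So the prime number theorem gives
\begin{equation}\label{pnt}
\sum_d\frac{\lambda_d}d=L^{-\infty},\qquad \sum_d\frac{\lambda'_d}d=\prod_{\ell\le z}(1-1/\ell)^{-1}+L^{-\infty}.
\end{equation}
In the same way, the Siegel--Walfisz and Vinogradov--Korobov estimates for $\mu$ (see \cite[Lemma 3.9]{MSTT}) give
\begin{equation}\label{vk}
\sum_{n\sim N}\beta_nn^{it}e(bn/f)=NL^{-\infty}\qquad(N\ll x,\ f\le L^{O(1)},\ |t|\le x^6).
\end{equation}

\subsection{The Type I term}

Fix $k$. In the first term of \eqref{vaughan}, replace $\varrho(n)$ by $\sum_{d_0\mid n}\mu(d_0)$, where $d_0$ runs over products of at most $L^{\eta/2}$ primes up to $z$. The two agree unless $n$ has more than $L^{\eta/2}$ prime factors, so by \eqref{shiu} the error is negligible in mean square. We now have divisors $d=d_0d_1$, with $d_0=x^{o(1)}$ and $d_1\le UV$ rough.

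If $1_{d\mid kph+1}$ is replaced by $1_{(d,kh)=1}/\phi(d)$, the sum factors. Up to negligible errors, the sum over $d_0$ is $\prod_{\ell\le z,\,\ell\nmid kh}(1-\frac1{\ell-1})$, and $1_{(d_1,kh)=1}/\phi(d_1)$ may be replaced by $1/d_1$. By \eqref{pnt} the result is $\Sg(kph)+L^{-\infty}$.

Since $\log(kph+1)=\log kh+\log p+O(1/x)$, it remains to prove
\begin{equation}\label{typeI}
\sum_h\psi(h/Y)\Big|\sum_d\xi_dE_d(h)\Big|^2=YP^2L^{-\infty},\qquad
E_d(h)=\sum_pu_p\Big(1_{d\mid kph+1}-\frac{1_{(d,kh)=1}}{\phi(d)}\Big).
\end{equation}
Here $\xi_d\ll L$, the weight $u_p$ is $w_p$ or $w_p(\log p)/L$, and $\psi\in C_c^\infty(0,\infty)$ majorizes $1_{[1,2]}$.

Consider first the mean of $E_dE_e$ over a period, and put $g=(d,e)$. We may assume $(de,kh)=1$. For a random unit $h$ modulo $[d,e]$, the residues modulo $d$ and $e$ are independent given $h\bmod g$. The conditional mean of $E_d$ is
\[
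\frac{\phi(g)}{\phi(d)}\Big(E_g(h)-\sum_{p\mid d}u_p1_{g\mid kph+1}\Big).
\]
The square of the bracket, summed over units $h\bmod g$, is $O(P^2L^{-B})$ for any $B$. This follows from Siegel--Walfisz if $g\le L^{2B}$, and is trivial otherwise. So the mean of $E_dE_e$ is $P^2L^{-\infty}/\phi([d,e])$, which is acceptable in \eqref{typeI}.

Next we bound the error in passing to these means. Terms containing $1_{(d,kh)=1}/\phi(d)$, or its analogue for $e$, give $UVx^{o(1)}$ by M\"obius inversion. The other terms with $p=p'$ give $YPL^{O(1)}$. For $p\ne p'$ put $a=kp$ and $a'=kp'$, and fix $d_0$, $e_0$ and $h$ modulo $q_0=[d_0,e_0]$. The conditions $d_1\mid ah+1$ and $e_1\mid a'h+1$ force $(d_1,e_1)=1$ and determine a class $h_0$ modulo $q_0d_1e_1$. With $b=aa'q_0$, reciprocity gives
\[
\frac{h_0}{q_0d_1e_1}\equiv(a-a')\frac{\overline{be_1}}{d_1}+c-\frac a{bd_1e_1}\pmod1,
\]
where $c$ depends only on $d_1,e_1$ modulo $b=x^{o(1)}$. Fix these classes, apply Poisson summation, and separate the smooth factors by Mellin inversion. To each nonzero frequency apply the bound of Duke, Friedlander and Iwaniec \cite[Theorem 2]{DFI}: for an integer $j\ne0$ and arbitrary coefficients,
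\[
\sum_{\substack{m\sim M,\ n\sim N\\ (m,n)=1}}a_mb_n\,e(j\overline m/n)\ll\|a\|_2\|b\|_2(|j|+MN)^{3/8}(M+N)^{11/48+\eps}.
\]
There are at most $x^{o(1)}d_1e_1/Y$ significant frequencies, each of weight $O(Y/d_1e_1)$. The total is $x^{o(1)}(UV)^{95/48}\ll x^{0.997}$. This proves \eqref{typeI}.

\subsection{The Type II term}

Restrict to $m\sim M$ and $n\sim N$, and rescale $\alpha$ so that $|\alpha_m|\le1$. Then
\begin{equation}\label{MN}
MN\asymp x,\qquad M\gg x^{1/600},\qquad N/M\gg x^{1/300}.
\end{equation}
With $C(y)=\sum_kw_k(\alpha*\beta)(ky+1)$ and $F_1=L^{A+5}$, it suffices to show that
\[
\mc V:=\sum_h\Big|\sum_pw_pC(ph)\Big|^2\ll xHPL/F_1 .
\]
For $F$ a fixed positive power of $L$, put $X_F=\lfloor X/F^2\rfloor$ and, for $d\in\Z$,
\[
\kappa_F(d)=\frac{\max(X_F-|d|,0)}{X_F^2}\sum_{f\le F}\ \sum_{\substack{b\bmod f\\ (b,f)=1}}e(bd/f),\qquad \nu_F(d)=1_{d=0}-\kappa_F(d).
\]
These functions are real and even, with $\sum|\kappa_F|\le F^2$ and $\kappa_F\ll F^4/X$. The formula for the Fej\'er kernel shows that $\widehat\nu_F\ll1$ everywhere, and that
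\begin{equation}\label{fejer}
\widehat\nu_F(\theta)\ll F^{-2}\qquad(|\theta-b/f|\le F/X,\ f\le F).
\end{equation}

By \eqref{shiu} we have $\sum C(y)^2\ll xHL^3$, so the terms $p=p'$ of $\mc V$ give $O(xHL^4)$. The others form a sum of $w_pw_{p'}C(y)C(y')$ over $py=p'y'$. We detect this equation by $(\kappa_{F_1}+\nu_{F_1})(py-p'y')$.

In the $\kappa$ part we restore the terms $p=p'$. They have $y=y'$ and cost $xH^2L^{O(1)}$. Call the result $\mc V_{\rm maj}$. In the $\nu$ part write $k'y+1=mn$ and $ky'+1=rs$, and discard the $O(H^2/G)$ pairs with $(k,k')>1$. By \eqref{shiu} this costs $xHPL^{O(1)}/G$. Call the result $\mc V_{\rm min}$. With $a=kp$, $a'=k'p'$ and $w_a=w_kw_p$, it is the sum of $w_aw_{a'}\nu_{F_1}(d)\alpha_m\beta_n\alpha_r\beta_s$ over the solutions of
\begin{equation}\label{edge}
amn-a'rs=t:=a-a'+dkk',\qquad(a,a')=1,\quad|d|\le X .
\end{equation}

\begin{prop}\label{minor}
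If $K$ is large enough in terms of $\eta$ and $A$, then $\mc V_{\rm min}\ll xHPL/F_1$.
\end{prop}

Proposition \ref{key} follows from this and the next lemma.

\begin{lem}\label{major}
We have $\mc V_{\rm maj}=xHPL^{-\infty}$.
\end{lem}

\begin{proof}
With $F=F_1$,
\[
\mc V_{\rm maj}=\sum_{b/f}X_F^{-2}\int\Big|\sum_{u<py\le u+X_F}w_pC(y)e(bpy/f)\Big|^2du .
\]
Fix $f$ and the classes of $p$ and $y$ modulo $f$. Let $\ms P(t)=\sum w_pp^{it}$ and $\ms C(t)=\sum C(y)y^{it}$, summed over these classes. Since $py\asymp xX$, Parseval's inequality for short intervals (see the proof of \cite[Lemma 14]{MR}) reduces the lemma to
\[
\int_{\mathbb R}|\ms P(t)\ms C(t)|^2\min\big(1,(xF^2/t)^2\big)\,dt=x^2P^2L^{-\infty}.
\]
Let $c>0$ be a small absolute constant, and let $\mc T$ be the set of $|t|\le x^2$ with $|\ms P(t)|>P^{1-c}$. The mean value theorem for $\ms C$ bounds the integral outside $\mc T$ by $x^2P^{2-2c+o(1)}$. The same theorem for $\ms P^j$, with $j=\lceil2\log x/\log P\rceil$, shows that $\mc T$ has measure $O(x^{5c})$. So it suffices to show that $\int_{\mc T\cap[-T,T]}|\ms C|^2=T^2L^{-\infty}$ for $x\le T\le x^2$.

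We have $y^{it}=k^{-it}(mn)^{it}(1-1/mn)^{it}$. For $mn\asymp x$ and $|t|\le T$, Fourier inversion with a smooth cutoff writes the last factor as $\int(mn)^{i\tau}\psi_t(\tau)\,d\tau$, where $\psi_t(\tau)\ll\min(1,(T/x\tau)^2)$. This majorant has integral $O(T/x)$, and $|\tau|>x^5$ may be ignored. By Minkowski's inequality it is enough to prove, for $|\tau|\le x^5$, that
\begin{equation}\label{sparse}
\int_{\mc T+\tau}\Big(\sum_k\Big|\sum_{mn\equiv1+ky_0\,(kf)}\alpha_m\beta_n(mn)^{it}\Big|\Big)^2dt=x^2L^{-\infty},
\end{equation}
where $y_0$ represents the class of $y$.

Put $A_t(g)=\sum_{b\bmod g}|\sum_{m\equiv b\,(g)}\alpha_mm^{it}|^2$, and define $B_t(g)$ in the same way from $\beta$. Since $(1+ky_0,kf)\mid f$, the integrand in \eqref{sparse} is at most $F^2\sum_kA_t(kf)\sum_kB_t(kf)$. Additive characters give
\[
\sum_kB_t(kf)\ll\sum_{g\le2HF}\frac1g\sum_{\substack{b\bmod g\\ (b,g)=1}}\Big|\sum_n\beta_nn^{it}e(bn/g)\Big|^2\ll N^2L^{-B}
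\]
for any $B$, by \eqref{vk} when $g\le L^B$ and by the large sieve otherwise.

For $g=kf$ and $|t|\le2x^2$, the estimates of Kusmin--Landau and van der Corput give
\[
\sum_{m\sim M,\ m\equiv b\,(g)}m^{it}\ll\frac Mg\Big(\frac1{1+|t|}+x^{-5c}\Big)
\]
if $c$ is small enough. By duality and Schur's test, $\int_{\mc T+\tau}A_t(g)\,dt\ll M^2L/g$. Summing over $k$ proves \eqref{sparse}.
\end{proof}

\section{Small sets in the determinant graph}\label{S4}

Put
\[
\Theta=F_1^{20}L^{1024},\quad F_2=\Theta^9,\quad\delta=F_2^{-6},\quad J=\lfloor L^{\eta/2}\rfloor,\quad\Delta=(J+K)^K,
\]
and fix $K$ so large that $J^{K/2}\ge L\Theta/\delta$. Also put
\[
R=\lfloor L^{-\eta}\log G\rfloor,\qquad R_0=L^{-\eta/4}\log G,\qquad\vartheta=e^{-R}.
\]
Then $\vartheta$ is negligible, while $1/\vartheta$ and $L^{R_0}$ are $G^{o(1)}$.

\subsection{The graph and its degrees}

A \emph{vertex} is a coprime pair $v=(m,s)$ with $m\sim M$ rough and $s\in\Z$. A solution of \eqref{edge} is an \emph{edge} from $(m,s)$ to $v'=(r,n)$, on which $a$ \emph{leaves} and $a'$ \emph{enters}. It is \emph{sharp} if $d=0$. Reversal takes the type $(a,a',d)$ to $(a',a,-d)$. Define the symmetric operators
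\[
T[\nu]g(v)=\frac1{HP}\sum_{\text{edges }v\to v'}w_aw_{a'}\nu(d)g(v').
\]
On vertices we use $\langle f,g\rangle=x^{-1}\sum_vf(v)g(v)$ and its norm $\|\cdot\|$. A function is \emph{tame} if it is $O(L^{O(1)})$ and supported on $s\ll N$. All counts of vertices and edges refer to $s\ll N$.

We have $(t,k)=1$, so $0<|t|<z$. Hence $(m,s)=(r,n)=1$ holds automatically in $\mc V_{\rm min}$, and
\begin{equation}\label{form}
\mc V_{\rm min}=xHP\,\langle f,T[\nu_{F_1}]f\rangle,\qquad f(m,s)=\alpha_m\beta_s .
\end{equation}
If $ms^*-m^*s=1$, then \eqref{edge} says that, for some integer $y$,
\begin{equation}\label{param}
(a'r,an)=t(m^*,s^*)+y(m,s).
\end{equation}

\begin{lem}\label{degree}
{\rm(a)} Fix $(a,a',d)$, $m$ and $s\bmod m$. The mean number of edges of this type from $(m,s)$ is $O(1/HP)$.

{\rm(b)} Fix $a$, $d$ and $m$, and count the edges from $(m,s)$ with $(s,a)=(n,a')=1$. The tenth power of this count, summed over $s$, is $O(NL^{1024})$.
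\end{lem}

\begin{proof}
Take $0\le m^*<m$, so that $y\ll HP$.

(a) The first coordinate of \eqref{param} fixes $y$ modulo $a'$, leaving $O(1)$ choices. Replacing $(s,s^*)$ by $(s+jm,s^*+jm^*)$ adds $ja'r$ to the second coordinate. So one class of $j$ modulo $a$ is permitted.

(b) Fix $s^*/s$ modulo $a$. For each $a'$ the second coordinate leaves $O(1)$ choices of $y$, and each confines $m^*$ to one class modulo $a'$. Given $m^*$, there are $O(N/Ma)$ values of $s$. The sum is therefore $\ll N\sum1/[a_1',\dots,a_{10}']\ll NL^{1024}$.
\end{proof}

If $(s,a)>1$ then $p\mid t$, so $p'\equiv dk\pmod p$. By part (a), such edges and their reversals contribute negligibly to forms in tame functions. Let $\deg(v,a)$ be the sum of $1_{d=0}+|\kappa_{F_1}(d)|$ over the other edges from $v$ on which $a$ leaves. It is invariant under $s\mapsto s+am$. By part (b), $\sum_{v,a}\deg(v,a)^{10}\ll xHP\Theta$.

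Let $W$ be $T[\nu_{F_1}]$ restricted to the edges with $(s,a)=(n,a')=1$ and $\deg(v,a),\deg(v',a')\le\Theta$. Its absolute row sums are at most $\Theta$. For tame $g_1,g_2$,
\begin{equation}\label{prune}
\langle g_1,(T[\nu_{F_1}]-W)g_2\rangle\ll\Theta^{-8}\sup|g_1|\sup|g_2| .
\end{equation}

\subsection{Padding}

Let $c_j$ be the sum of $1/D$ over products $D$ of $j$ distinct primes of $\mc G$. Then $c_1\asymp\log L$, $c_{j+1}\le c_1c_j/(j+1)$ and $c_{J-1}\le Jc_J$. Choose $D_0$ so that the set $\mc D$ of products $D\sim D_0$ of $J$ distinct primes of $\mc G$ has $|\mc D|\ge D_0c_J/L$. Any given prime divides a proportion $O(L^2/G)$ of $\mc D$. Put
\[
\mc E=\{Dkp:\ D\in\mc D,\ k\in\mc K,\ (D,k)=1,\ p\in\mc P\}.
\]
Its elements have size $\asymp E_0:=D_0HP=P^{1+o(1)}$, and
\begin{equation}\label{pads}
\Delta|\mc E|\ll\Delta E_0c_{J+K}\ll L^2HP|\mc D| .
\end{equation}

A \emph{state} is a pair $(v,E)$ with $E\in\mc E$ and $(s,E)=1$. It is determined by the primitive vector $(Em,s)$, because $m$ is rough. For each edge of $W$, and each $D\in\mc D$ coprime to $aa'sn$, join $(v,Da)$ to $(v',Da')$. Two states are joined at most once, and their values of $s/(Em)$ then differ by $O(1/E_0M^2)$. The construction is invariant under the \emph{shear} $s\mapsto s+Em$. The sharp edges form a graph $\Gamma$ of maximum degree at most $\Delta\Theta$.

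Call an edge of $\Gamma$ from a state $\mathbf s_1$ \emph{bad} if there are $\ell,\ell'\in\mc G$ and an edge of $\Gamma$ from a state $\mathbf s_2\ne\mathbf s_1$ such that
\begin{itemize}
\item on both edges the prime $\ell$ leaves and the prime $\ell'$ enters;
\item $\mathbf s_1$ and $\mathbf s_2$ are joined by a path in $\Gamma$ of length at most $R_0$ on which $\ell$ never leaves.
\end{itemize}
To count bad edges we use a lemma in the spirit of \cite{CG}.

\begin{lem}\label{hyp}
Let $\ms q(y_1,y_2)=b_0y_1y_2+b_1y_1+b_2y_2+b_3$ have integer coefficients, with $b_0\ne0$ and $b_0b_3\ne b_1b_2$. Let $Z\gg B$ with $B$ large, and let $\xi_i,\zeta_i$ be real. Suppose all these numbers are $O(Q^{O(1)})$, and that $\|h\xi_1\|_{\mathbb R/\Z}\ge B^{-1/2}$ for $1\le h\le B^{1/10}$. Then there are $O(LZB^{-1/20})$ triples $(\ell,y_1,y_2)$ with
\[
\ell\sim Z,\qquad y_i=\xi_i\ell+\zeta_i+O(1),\qquad\ell\mid\ms q(y_1,y_2).
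\]
\end{lem}

\begin{proof}
By Dirichlet's theorem there are $h\le B^{1/10}$ and integers $e_i$ with $\rho:=\max|h\xi_i-e_i|\ll B^{-1/20}$. By hypothesis $\rho\ge B^{-1/2}$. Fix a residue $\ell_0$, write $\ell=\ell_0+hj$, and put $u_i=y_i-e_ij$. The point $(u_1,u_2)$ lies within $O(1)$ of a segment of length $O(S)$, where $S=\rho Z/h\gg B^{2/5}$. Also $\ell$ divides the integer
\[
h^2\ms q(u_1-e_1\ell_0/h,\ u_2-e_2\ell_0/h).
\]
The $O(S)$ points where this is nonzero give $O(L)$ primes each. The others lie on a hyperbola, so by Jarn\'ik's bound for strictly convex arcs there are $O(S^{2/3})$ of them. Each arises from $O(1/\rho)$ values of $j$. The total is $\ll h(LS+S^{2/3}/\rho)=L\rho Z+ZS^{-1/3}$.
\end{proof}

\begin{lem}\label{bad}
The number of bad edges is $xHP|\mc D|L^{-\infty}$.
\end{lem}

\begin{proof}
Write $\mathbf s_i=((m_i,s_i),\ell E_i)$. Fix $m_1$ and $E_1$, so that $\ell\asymp Z:=E_0/E_1$. The sum of $Z$ over $E_1$ is $O(LHP|\mc D|)$. It therefore suffices to show that, for all but $O(N/P)$ values of $s_1$, at most $ZG^{-1/100}$ primes $\ell$ give a bad edge.

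Put $\mathbf z_i=(u_i,s_i)=(E_im_i,s_i)$. Choose $\mathbf z_i^*=(u_i^*,s_i^*)$ with $\det(\mathbf z_i,\mathbf z_i^*)=1$ and $\theta_i=u_i^*/u_i\in[0,1)$. The path gives $\det(\mathbf z_1,\mathbf z_2)\ll R_0E_1$. Hence $(\mathbf z_2,\mathbf z_2^*)=(\mathbf z_1,\mathbf z_1^*)g$ for some $g\in SL_2(\Z)$ with entries $O(P^2)$. Let $a_i=\ell e_i$ leave and $a_i'$ enter on the two edges.

A \emph{datum} consists of $g,E_2,e_1,e_2$ and intervals of length $P^{-10}$ containing $\theta_1$ and $\theta_2$. There are $P^{O(1)}$ data. For a given $s_1$ only $G^{o(1)}$ of them occur, over all $\ell$, since the path follows edges of $W$ that do not involve $\ell$. So an exceptional $s_1$ has a datum serving at least $ZG^{-1/90}$ primes $\ell$. Fix the datum.

Apply \eqref{param} with $(m^*,s^*)=(u_i^*,E_is_i^*)$. Define $0\le\tau_i<\ell$ by $\tau_i\equiv(E_i/e_i)s_i^*/s_i\pmod\ell$. The second coordinate gives $y=a_i'e_i\tau_i-a_iy_i$ with $y_i\in\Z$. The first then gives
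\begin{equation}\label{wit}
y_i=a_i'\Big(\frac{\tau_i}\ell-\frac{E_i\theta_i}{a_i}\Big)+E_i\theta_i+O(1),\qquad a_i'\mid E_iu_i^*-y_iu_i .
\end{equation}
In the first relation we may replace $\theta_i$ by an endpoint of its interval. A \emph{witness} for $\ell$ is a tuple $(a_1',a_2',y_1,y_2)$ satisfying \eqref{wit}, with $(a_i',\ell E_i)=1$ and with a prime $\ell'\in\mc G$ dividing both $a_i'$.

Let $l=\lceil C\log P/\log G\rceil$ with $C$ a large constant, so that $P^l=x^{o(1)}$ by \eqref{range}. We count $l$-tuples of witnesses for distinct primes $\ell$. The variable $u_1^*$ runs over an interval of length $u_1P^{-10}$. Given $u_1^*$, the variable $s_1$ runs over $O(N/u_1)$ terms of a progression. Along it, $(s_1:s_1^*)$ takes each value in $\mathbb P^1(\mathbb F_\ell)$ at most once per period $\ell$. Both lengths exceed a power of $x$, by \eqref{MN}. So, at the cost of a factor $O(1)^l$, we may treat these projective points and the residues of $u_1^*$ modulo primes as independent and uniform.

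Expose the witnesses one at a time. Let $\mc U$ consist of the primes dividing $E_1$ or an earlier $a_i'$. Then $|\mc U|\le L$. Condition on $u_1^*$ modulo these primes, with $(u_1,u_1^*)$ nonzero modulo each. For a prime outside $\mc U$, the divisibility in \eqref{wit} has probability at most its reciprocal. The product of these reciprocals, summed over all $(a_1',a_2')$, is $L^{O(1)}$. We gain a further power of $G$ in each of two cases.

Suppose some $\ell''\in\mc U$ divides $a_i'$. Then $y_i$ is fixed modulo $\ell''$. This confines $(a_i'/\ell'')\tau_i/\ell$ to an arc of length $O(1/\ell'')$ modulo $1$, an event of probability $O(1/G)$.

Otherwise fix $a_1'/\ell'$ and $a_2'/\ell'$, and vary $\ell'$. The two conditions modulo $\ell'$ are compatible only if $\ell'$ divides
\[
\ms q(y_1,y_2)=\det(E_1\mathbf z_1^*-y_1\mathbf z_1,\ E_2\mathbf z_2^*-y_2\mathbf z_2).
\]
This polynomial depends only on the datum. It has $b_0=\det(\mathbf z_1,\mathbf z_2)\ne0$ and $|b_0b_3-b_1b_2|=E_1E_2$. The Diophantine hypothesis of Lemma \ref{hyp}, with $B=G$, fails for a proportion $O(G^{-2/5})$ of the $\tau_1$. When it holds, the lemma saves $LG^{-1/20}$.

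Thus each $\ell$ has conditionally at most $G^{-1/25}$ witnesses on average, and the expected number of $l$-tuples is $O(ZG^{-1/25})^l$. By Markov's inequality, the datum serves $ZG^{-1/90}$ primes for $O(NG^{-l/40})$ values of $s_1$. Take $C$ large and sum over the data.
\end{proof}

Delete the edges that are bad in either direction, and call the resulting graph $\Gamma'$. It is still invariant under the shear.

\begin{lem}\label{small}
A subgraph of $\Gamma'$ with $n\le2(\Delta\Theta)^R$ vertices has $O(nL\Theta)$ edges.
\end{lem}

\begin{proof}
To \emph{freeze} a prime $\ell\in\mc G$ in such a subgraph, first delete the edges on which $\ell$ leaves or enters. Then, among the states with $\ell\mid E$, grow a ball until its boundary edges number at most $1/(100J)$ times its internal edges. Delete the boundary and repeat on the remaining states. The resulting \emph{$\ell$-clusters} have diameter $O(J\log2n)$, which is less than $R_0$.

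Freeze the primes of $\mc G$ in random order, and stop after a uniformly random number of steps below $|\mc G|/(100K)$. At any time, say that an unfrozen prime $\ell\mid E$ \emph{splits} the state $(v,E)$ if its component has size $c\ge2$ and freezing $\ell$ next would leave it in a cluster of size at most $c^{2/3}$.

A state can actually be split only $O(\log L)$ times, since $\log n\le L$. At each step this happens with probability at least $|\mc G|^{-1}$ times its number of splitting primes. So at the stopping time it has $O(\log L)$ splitting primes on average. An edge is lost through the freezing of one of its $2K$ primes with probability at most $1/50$. Ball growing removes at most a fraction $1/50$ of the edges in all. Hence in some outcome half of the edges survive and have $O(\log L)$ splitting primes at each end.

Among these, $O(n\Theta(\log L)^K)$ have an end at which all $K$ leaving primes of $\mc G$ are splitting. Consider any other such edge, in a component of size $c$. For some leaving $\ell$ and entering $\ell'$, it joins an $\ell$-cluster to an $\ell'$-cluster, both of size greater than $c^{2/3}$. Here each cluster is the one that would arise if its prime were frozen next. Each state lies in at most $2J$ clusters, so the component has at most $2Jc^{1/3}$ large ones. A given ordered pair of clusters is joined in this way by at most one edge, for two such edges would be bad. So there are at most $4J^2n$ edges of this kind.
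\end{proof}

Let $T_0$ be the adjacency matrix of $\Gamma'$ with weights $w_aw_{a'}$. Let $T_1$ be the matrix of all padded edges with weights $w_aw_{a'}\kappa_{F_1}(d)$. Put
\[
W^\sharp=T_0-T_1,\qquad \ms A=(T_0/\delta\Delta)^{2R}+(T_1/\delta\Delta)^2 .
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for unnormalized Euclidean products and norms. A function on vertices is also regarded as a function on states.

\begin{lem}\label{thin}
{\rm(a)} The absolute row sums of $W^\sharp$ are at most $\Delta\Theta$. For tame $g$, the function $Wg-(HP|\mc D|)^{-1}\sum_EW^\sharp g(\cdot,E)$ is tame and has negligible norm.

{\rm(b)} The matrix $\ms A$ is positive semidefinite and shear invariant. Its diagonal entries are $O(\vartheta^2)$, and its absolute row sums are at most $P^{o(1)}$.

{\rm(c)} If $(g,\ms Ag)\le\|g\|_2^2$, then $\|W^\sharp g\|_2\le2\delta\Delta\|g\|_2$.
\end{lem}

\begin{proof}
Each edge of $W$ is padded by all but a negligible proportion of $\mc D$, so (a) follows from Lemma \ref{bad}.

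By Lemma \ref{small}, a ball of radius $R$ in $\Gamma'$ can be oriented with out-degrees $O(L\Theta)$. By Schur's test and the choice of $K$, the norm of $T_0$ on this ball is $O(\Theta\sqrt{L\Delta})\le\delta\Delta/e$. This bounds the diagonal of the first term of $\ms A$ by $\vartheta^2$. The diagonal of the second is at most $P^{-1+o(1)}$. The row sums are at most $2(\Theta/\delta)^{2R}$, which proves (b).

Part (c) follows by applying Jensen's inequality to the spectral measure of $T_0^2$, and directly for $T_1$.
\end{proof}

\section{Proof of Proposition \ref{minor}}\label{S5}

\begin{lem}\label{outer}
Let $g_1,g_2$ be tame.

{\rm(a)} $\langle g_1,T[\nu_{F_1}-\nu_{F_2}]g_2\rangle\ll(L/F_1)\|g_1\|\|g_2\|+L^{-\infty}$.

{\rm(b)} If $|g_1|,|g_2|\le1$, then $\langle Wg_1,T[\nu_{F_2}]Wg_2\rangle\ll L^5\Theta^2/F_2$.
\end{lem}

\begin{proof}[Deduction of Proposition \ref{minor}]
With $f$ as in \eqref{form}, put $f_1=Wf$ and $f_2=Wf_1$, so that $|f_i|\le\Theta^i$. By \eqref{prune} and both parts of the lemma,
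\[
\|f_2\|^2=\langle f_1,Wf_2\rangle\ll(L/F_1)\|f_1\|\|f_2\|+\Theta^{-5}.
\]
Also $\|f_1\|^2=\langle f,f_2\rangle\ll\|f_2\|$. Hence $\|f_2\|\ll(L/F_1)^2$, and so $\langle f,Wf\rangle\ll\|f_1\|\ll L/F_1$. Now apply \eqref{prune} once more.
\end{proof}

We prove part (b) of the lemma first. Write $F=F_2$, $\nu=\nu_F$, $h_i=W^\sharp g_i$ and $\mc N=xHP|\mc E|^2$. By Lemmas \ref{degree} and \ref{thin}(a) and by \eqref{pads}, it suffices to show that
\begin{equation}\label{goal}
\sum_{E,E'\in\mc E}\ \sum_{\text{edges }v\to v'}w_aw_{a'}\nu(d)\,h_1(v,E)\,h_2(v',E')\ll\frac LF(\Delta\Theta)^2\mc N .
\end{equation}
All edges have $p\ne p'$. By averaging over partitions $\mc P=\mc P_1\cup\mc P_2$, we may assume that $p'\in\mc P_1$ and $p\in\mc P_2$.

\subsection{Blocks}

Call a coprime pair $(m,\sigma)$ \emph{regular} if $\|j\overline\sigma/m\|_{\mathbb R/\Z}\ge P^{-1/2}$ for $1\le j\le P^{1/3}$. Every nonzero $(e_1,e_2)\in\Z^2$ then satisfies
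\begin{equation}\label{reg}
|e_1|\ge MP^{-1/2}\quad\text{or}\quad|me_2-\sigma e_1|>P^{1/3}.
\end{equation}
A proportion $O(P^{-1/6})$ of the classes modulo $m$ is irregular. By Lemma \ref{degree}(a) we may discard the terms of \eqref{goal} in which $(m,p's)$ or $(r,pn)$ is irregular, or $(pp',EE')>1$.

A \emph{row} is a tuple $(m,\sigma,E,E',k,p')$ with $m\sim M$ rough, $(m,\sigma)$ regular, $(\sigma,E)=1$, $p'\in\mc P_1$ and $p'\nmid EE'$. Its \emph{slope} is $\sigma/(EE'km)$. Its \emph{class} is $(p',\iota)$, where $\sigma+\iota EE'km\equiv0\pmod{p'}$. A \emph{column} $(r,\sigma',E,E',k',p)$ is defined symmetrically, with $(\sigma',E')=1$ and $p\in\mc P_2$.

For a row and a column with the same $E,E'$ and with $(k,k')=1$, put
\[
d=\frac{m\sigma'-p}{k'}-\frac{r\sigma-p'}k .
\]
Let $\ms S$ have entry $\nu(d)$ when $d\in\Z$, and zero in all other cases. Write $\ms S=\ms S_0-\ms S_1$ according to $\nu=1_{d=0}-\kappa_F$. The terms of \eqref{goal} correspond to the rows with $\sigma=p's$ and the columns with $\sigma'=pn$. We call these \emph{actual}, and give them the values $w_kw_{p'}h_1(v,E)$ and $w_{k'}w_ph_2(v',E')$.

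Nonzero entries join slopes differing by $O(P/E_0^2HM^2)$. A step of $W^\sharp$ changes the slope of an actual row or column by the same order. Divide $[0,1)$ into equal intervals $I$ whose length is a large constant times this quantity. Then \eqref{goal} splits into $O(x)$ \emph{blocks} $(I,j)$, with row slopes in $I+j$ and column slopes in the tripled interval. Here $j$ runs over an interval of integers of length $\asymp PN/(E_0^2HM)\ge x^{1/400}$.

Fix $I$, and restrict $\ms S$ to all rows with slope in $I$ and all columns with slope in its triple. By the spacing of Farey fractions there are $O(HP^2|\mc E|^2)\le P^5$ of each. Adding $j$ to all slopes preserves $d$ and regularity. Hence the matrix of the block $(I,j)$ is
\[
\Pi_j\ms S\Pi_j',
\]
where $\Pi_j$ and $\Pi'_j$ select the rows and columns whose class has $\iota\equiv j$. The matrix $\ms S$ does not depend on $j$.

\begin{lem}\label{Sbounds}
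{\rm(a)} $\|\ms S\|\ll PL/F$.

{\rm(b)} The absolute row sums of $\ms S_0$ and $\ms S_1$ are $O(P)$ and $O(PF^2)$ respectively.

{\rm(c)} Within one class of columns, a row of $\ms S_0$ has at most one nonzero entry, and a row of $\ms S_1$ has absolute sum at most $P^{-1/4}$.

The same statements hold with rows and columns interchanged.
\end{lem}

\begin{proof}
Fix $E,E',k,k'$. Then $d\in\Z$ exactly when $m\equiv p/\sigma'\pmod{k'}$ and $r\equiv p'/\sigma\pmod k$. So the matrix is a direct sum over the common residues $b'$ and $b$. In one summand write
\[
m=b'+k'm_1,\quad p'=b\sigma+ki,\quad r=b+kr_1,\quad p=b'\sigma'+k'i' .
\]
Then $d=m_1\sigma'-r_1\sigma+i-i'$. The differences of the vectors $(m_1,\sigma)$, and those of the vectors $(r_1,\sigma')$, lie in a single symmetric parallelogram of area $O(X)$. By \eqref{reg} its first minimum is $\gg P^{-2/3}$. In a reduced basis of $\Z^2$, its integer points therefore lie in a box with half-sides $X_2\le X_1\ll P^{2/3}$, where $X_1X_2\ll X$. The box has $O(X)$ integer points. Summing over $i'$ and $k'$ proves (b).

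Let $i,i'$ range over $\Z$ and take Fourier transforms. The summand has norm at most the supremum over $\theta$ of $|\widehat\nu(\theta)|$ times the norm of $e(\theta\det(\mathbf y,\mathbf y'))$ on the box; translations only multiply rows and columns by phases. This last matrix is the tensor product of $(e(\theta y_1y_2))_{|y_1|\le X_1,|y_2|\le X_2}$ with its adjoint. Choose a reduced fraction $c/f$ with $f\le X/F$ and $|\theta-c/f|\le F/(fX)$. If $f>F$, the norm is
\[
\ll\sum_{|y|\le2X_2}\min\big(X_1+1,\|y\theta\|_{\mathbb R/\Z}^{-1}\big)\ll(X/f+X_1+f)L\ll XL/F .
\]
If $f\le F$, use the trivial bound $O(X)$ and \eqref{fejer}. Schur's test in $k,k'$ gives (a).

For (c), fix $E,E',k'$ and a class $(p,\iota)$. As before, the differences of the vectors $(r,\sigma')$ have coordinates $O(P^{2/3})$ in a reduced basis. They satisfy a nontrivial linear congruence modulo $p$, so there are $O(P^{2/3})$ of them. Since $\kappa_F\ll P^{-1+o(1)}$, the claim for $\ms S_1$ follows.

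Finally, suppose that two columns of this class have $d=0$ with the same row. Reducing modulo $p$ gives $r_1\equiv r_2$ and $k_2'\sigma_1'\equiv k_1'\sigma_2'$. The integer vector
\[
(e_1,e_2)=p^{-1}\big(k_1'k_2'(r_1-r_2),\ k(k_2'\sigma_1'-k_1'\sigma_2')\big)
\]
has $e_1\ll H^2M/P$ and $me_2-\sigma e_1=k(k_2'-k_1')$. By \eqref{reg} it is zero, so the two columns coincide.
\end{proof}

\subsection{Projections}

Fix a row class $(p',\iota)$ together with $k$ and $E'$. For any $j\equiv\iota\pmod{p'}$, these rows correspond to distinct states $((m,s),E)$, with $s=(\sigma+jEE'km)/p'$. By shear invariance, the restriction of $\ms A$ to these states does not depend on $j$. Denote the direct sum of all these restrictions again by $\ms A$, and let $\Phi$ project onto its eigenspaces with eigenvalue greater than $1$. Then $\Phi\le\ms A$, and $\Phi$ commutes with every $\Pi_j$. Define $\Phi'$ on columns in the same way.

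Call a nonzero entry of $\ms S_0$ in a row $\rho_1$ \emph{crowded} if $\sum|\ms A(\rho_1,\rho_2)|>P^{-1/50}$, where the sum is over the rows $\rho_2\ne\rho_1$ having a nonzero entry of $\ms S_0$ in the same column class. We claim that each row has at most $P^{0.98}$ crowded entries.

Fix $\rho_1\ne\rho_2$ with $\ms A(\rho_1,\rho_2)\ne0$, and fix $k_1',k_2'$. Take $m_i\sigma_i^*-m_i^*\sigma_i=1$ with $0\le m_i^*<m_i$. The two entries satisfy
\[
(k_i'r_i,k\sigma_i')=(kp-k_i'p')(m_i^*,\sigma_i^*)+y_i(m_i,\sigma_i),\qquad y_i=-(kp-k_i'p')\frac{m_i^*}{m_i}+O(H).
\]
If the column classes agree, the vectors $(E_ik_i'r_i,k\sigma_i')$ are parallel modulo $p$. So $p\mid\ms q(y_1,y_2)$ for a polynomial independent of $p$, with
\[
b_0=E_1m_1\sigma_2-E_2m_2\sigma_1\ne0,\qquad|b_0b_3-b_1b_2|=E_1E_2k_1'k_2'p'^2 .
\]
By regularity, Lemma \ref{hyp} applies with $B=Z=P$, and gives $O(H^2LP^{19/20})$ solutions. The claim now follows from the row sum bound in Lemma \ref{thin}(b).

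Delete the crowded entries, and those defined symmetrically from the columns. By Schur's test this changes $\ms S$ by $O(P^{0.99})$ in norm, so Lemma \ref{Sbounds} still holds. Each entry is selected for a proportion $O(P^{-2})$ of the $j$, so \eqref{goal} changes by $\mc NL^{-\infty}$.

Now let $\mc U$ be the set of rows with a remaining entry of $\ms S_0$ in a given column class. By Lemma \ref{thin}(b),
\begin{equation}\label{rip}
\|\Phi1_{\mc U}\|^2\le\|1_{\mc U}\ms A1_{\mc U}\|\ll\vartheta^2 .
\end{equation}
Put $\ms Y=\Phi\ms S\Phi'$. For a row class $c$ and a column class $c'$, \eqref{rip}, its analogue for columns, and Lemma \ref{Sbounds} give
\begin{equation}\label{Y}
\|\ms Y\|\ll PL/F,\qquad\|1_c\ms Y\|,\ \|\ms Y1_{c'}\|\ll\vartheta\sqrt P,\qquad\|1_c\ms Y1_{c'}\|\ll\vartheta .
\end{equation}

\subsection{Random selection}

For $\mc S\subset\mc P_2$, let $\ms D_{\mc S}$ be the diagonal matrix of row sums of $\ms S_0+|\ms S_1|$ over the selected columns with $p\in\mc S$. Put $\ms D=\ms D_{\mc P_2}$, and define $\ms D'$ on columns similarly. We have $\ms D_{\{p\}}\le2$, and $\|\Phi\ms D_{\{p\}}\Phi\|\ll\vartheta^2$ by \eqref{rip}.

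\begin{lem}\label{random}
For all but a proportion $O(P^{-50})$ of the $j$,
\[
\|\Pi_j\ms Y\Pi_j'\|\ll L/F,\qquad\|\ms D\Phi\|^2+\|\ms D'\Phi'\|^2\ll LF^4 .
\]
\end{lem}

\begin{proof}
Suppose first that the residues of $j$ modulo the primes of $\mc P$ are independent and uniform, and let $\E$ refer to this model. Then $\E\Pi,\E\Pi'\le1/P$ and $\E\ms D\ll F^2$. We use the following case of the matrix Bernstein inequality \cite[Theorem 1.4]{Tr}. If $0\le\ms X_p\le b$ are independent matrices of order at most $P^5$, and $\|\sum\E\ms X_p\|\le\mu$, then with probability $1-O(e^{-L})$
\[
\Big\|\sum_p(\ms X_p-\E\ms X_p)\Big\|\ll L(\sqrt{b\mu}+b).
\]
With \eqref{Y}, this gives $\|1_c\ms Y\Pi'\|\ll L\vartheta$ for all $c$, and $\|\ms D\|\ll LF^2$, outside an event of probability $O(e^{-L/2})$.

Number the primes of $\mc P_2$ in binary. The digits give $O(L)$ partitions $\mc P_2=\mc S\cup\mc S'$, which we take in both orders, and any two primes are separated by one of them. Consider the symmetric matrices
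\begin{align*}
\ms Z_1&=P^{-1}\ms Y(\Pi'-\E\Pi')\ms Y^*,&\ms Z_2&=\Pi'\ms Y^*(\Pi-\E\Pi)\ms Y\Pi',\\
\ms Z_3&=\Phi(\ms D_{\mc S}-\E\ms D_{\mc S})\Phi,&\ms Z_4&=\Phi(\ms D_{\mc S}-\E\ms D_{\mc S})\ms D_{\mc S'}\Phi .
\end{align*}
Condition on $\Pi'$ for $\ms Z_2$, and on the primes of $\mc S'$ for $\ms Z_4$. Taking the matrices in this order, Bernstein's inequality applies to each with $b\ll\vartheta^2L^{O(1)}$ and $\mu\ll L^{O(1)}$. So all have norm at most $\vartheta^{3/4}$, with probability $1-O(e^{-L/2})$. Their norms are always at most $P^{O(1)}$.

Let $l=\lceil300\log P/R\rceil$. By \eqref{range}, $P^l=x^{o(1)}$. For each of these matrices, $\operatorname{tr}\ms Z^{2l}$ is a combination of indicators of residue classes of $j$, with moduli and total coefficient mass at most $P^{O(l)}$. Its mean over the actual range of $j$ therefore differs from its expectation by $O(x^{-1/500})$. Hence this mean is $O(P^5\vartheta^{3l/2})$. By Markov's inequality, all the $\ms Z_i$ have norm at most $\vartheta^{1/2}$ for all but a proportion $O(P^{-50})$ of the $j$.

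For those $j$ we have $\|\Pi\ms Y\Pi'\|^2\le\|\ms Z_2\|+\|\ms Z_1\|+\|\ms Y\|^2/P^2\ll(L/F)^2$. Also $\ms D^2\le2\ms D+\sum\ms D_{\mc S}\ms D_{\mc S'}$, so $\|\Phi\ms D^2\Phi\|\ll LF^4$. The columns are treated symmetrically.
\end{proof}

\begin{proof}[Proof of Lemma \ref{outer}]
(b) The blocks excluded in Lemma \ref{random} contribute $O(xP^{-30})$ to \eqref{goal}. Take the direct sum of the others, and let $\mathbf f,\mathbf g$ be the vectors of row and column values. Put $\mc M=\Delta\Theta\sqrt{\mc N}$, so that $\|\mathbf f\|_2,\|\mathbf g\|_2\ll\mc M$. Write $\mathbf f=\mathbf f_1+\mathbf f_2$ with $\mathbf f_1=\Phi\mathbf f$, and split $\mathbf g$ likewise. By Lemma \ref{random},
\[
(\mathbf f_1,\ms S\mathbf g_1)\ll(L/F)\mc M^2 .
\]

In one block, with $p',k,E'$ fixed, regard $\mathbf f_2$ as a function on states. It satisfies the hypothesis of Lemma \ref{thin}(c), so
\[
\|\mathbf f_2\|_2^2\le|(W^\sharp\mathbf f_2,g_1)|\le2\delta\Delta\|\mathbf f_2\|_2\|\widetilde g_1\|_2 ,
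\]
where $\widetilde g_1$ is $g_1$ restricted to the states with slope in the tripled interval. Summing squares gives $\|\mathbf f_2\|_2\ll\delta\mc M$ on the whole direct sum.

Averaging over $j$ shows that the squares of the entries of $\ms D$ at selected rows have sum $O(F^4\mc N)$. Thus $\|\ms D\mathbf f\|_2\ll F^2\mc M$, and Lemma \ref{random} gives $\|\ms D\mathbf f_i\|_2\ll L^{1/2}F^2\mc M$ for $i=1,2$. The same bounds hold for $\mathbf g$. For selected vectors,
\[
|(\mathbf u,\ms S\mathbf v)|^2\le(\mathbf u,\ms D\mathbf u)(\mathbf v,\ms D'\mathbf v).
\]
So the terms involving $\mathbf f_2$ or $\mathbf g_2$ are $O(\delta^{1/2}L^{1/2}F^2\mc M^2)$. Since $\delta=F^{-6}$, this proves \eqref{goal}.

(a) Repeat the argument with $E=E'=E_0=1$, $h_i=g_i$, $\Phi=\Phi'=1$ and $\nu=\nu_{F_1}-\nu_{F_2}$. This kernel satisfies \eqref{fejer} with $F=F_1$. It has no sharp part, so $\ms S_0=0$. Then \eqref{Y} holds with $F=F_1$ by the proof of Lemma \ref{Sbounds} alone. The first bound of Lemma \ref{random} and Cauchy's inequality over the blocks complete the proof.
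\end{proof}

\end{document}
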